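\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rec}[lem]{Recollection}
\newtheorem{df}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{cons}[lem]{Construction}
\newtheorem{nota}[lem]{Notation}
\newtheorem{quest}[lem]{Question}

\newcommand{\D}{\mathrm{D}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}
\begin{center}
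{\large\bf SMASHING AND LOCALIZING SUBCATEGORIES\\ FOR PERFECT RINGS AND VALUATION DOMAINS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
\medskip

\noindent We classify the smashing subcategories of the derived category $\D(R)$ of a perfect $\mathbb{F}_p$-algebra $R$ of finite valuative dimension, such as the perfection of an algebraic variety. They correspond to the open subsets of the Berkovich spectrum of $R$ modulo rescaling. The same space classifies the Bousfield classes and the minimal and prime localizing subcategories. We also classify all localizing subcategories for valuation domains of finite Krull dimension, in any characteristic, and for perfections of one-dimensional noetherian rings. In particular, Keller's counterexample to the telescope conjecture has exactly eight localizing subcategories.

\section{\bf Introduction}

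For a commutative noetherian ring $R$, Neeman \cite{Nee92} showed that the localizing subcategories of $\D(R)$ correspond to the subsets of $\mathrm{Spec}(R)$, and that every smashing subcategory is compactly generated. Keller \cite{Kel94} showed that the second statement fails for the local ring at the origin of $k[t^{1/\ell^{\infty}}]$. This left the problem of saying what the smashing and localizing subcategories are when the Zariski spectrum no longer controls them.

Bazzoni and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{BS17b} solved the smashing problem for valuation domains and, more generally, described the smashing localizations of rings of weak global dimension at most one. Balchin and Tecklenburg \cite{BT24} worked out the resulting frames for valuation domains of finite Krull dimension. Balchin and Stevenson \cite{BS21} introduced spectra of smashing and of prime localizing ideals, with Keller's ring as a test case. As far as we know, two things have remained open. The localizing subcategories have not been classified for Keller's ring itself, and the smashing subcategories have not been classified for its higher-dimensional analogues, beginning with $k[x^{1/p^{\infty}},y^{1/p^{\infty}}]$.

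In this paper we settle both problems. The first answer is Theorem \ref{thm:val}.

\vspace{2mm}
{\bf Theorem 1.1 } Let $V$ be a valuation domain of finite Krull dimension $n$, with $m$ nonzero idempotent prime ideals. There is a set $\mathcal{C}$ of $n+1+m$ explicit modules and a bijection
\[
\{\text{localizing subcategories of }\D(V)\}\simeq\{\text{subsets of }\mathcal{C}\}.
\]

For the second, let $R$ be a perfect $\mathbb{F}_p$-algebra of finite valuative dimension. Examples are the perfection of a noetherian $\mathbb{F}_p$-algebra of finite Krull dimension, and the absolute integral closure of such a domain. Let $\X(R)$ be the space of multiplicative seminorms $R\to[0,1]$, taken up to positive powers. We attach to each complex a support in $\X(R)$. Theorem \ref{thm:smash} then reads as follows.

\vspace{2mm}
{\bf Theorem 1.2 } Support induces a bijection
\[
\{\text{smashing subcategories of }\D(R)\}\simeq\{\text{open subsets of }\X(R)\}.
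\]

Thus the smashing spectrum of $R$ is a Berkovich space modulo rescaling. For the perfection of $k[[x,y]]$ it contains real intervals, although the Balmer spectrum is the noetherian space $\mathrm{Spec}\,k[[x,y]]$. The points of $\X(R)$ have further descriptions, given in Theorems \ref{thm:bous} and \ref{thm:prime}.

\vspace{2mm}
{\bf Theorem 1.3 } There are bijections
\begin{align*}
\{\text{Bousfield classes of }\D(R)\}&\simeq\{\text{subsets of }\X(R)\},\\
\{\text{minimal localizing subcategories of }\D(R)\}&\simeq\X(R),\\
\{\text{prime localizing subcategories of }\D(R)\}&\simeq\X(R).
\end{align*}

Theorem \ref{thm:dich} says exactly how far the first half of Neeman's theorem extends to perfections.

\vspace{2mm}
{\bf Theorem 1.4 } Let $R$ be the perfection of a noetherian $\mathbb{F}_p$-algebra of finite Krull dimension $d$. Support induces a bijection between all localizing subcategories of $\D(R)$ and the subsets of $\X(R)$ if and only if $d\leq 1$.

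\vspace{2mm}
For $d\geq 2$ we do not classify the remaining localizing subcategories; see Question \ref{quest}.

Our method comes from Xu's classification of localizing ideals for global representations and $\mathrm{FI}$-modules \cite{Xu26}. Xu separates a part generated by characteristic objects from a generic part, and shows that the latter is minimal. The key step is that a torsion-free homology class gives a split monomorphism after tensoring with a suitable injective object \cite[Lemma 6.5, Proposition 6.10]{Xu26}. For a non-discrete valuation ring $V$ of rank one, the part that no residue field sees consists of torsion complexes, so it has no torsion-free classes. We tensor with $V/b$ and use classes which are almost free over $V/b$. These give monomorphisms which split, on perfect approximations, up to a factor of absolute value arbitrarily close to $1$. That is enough for minimality.

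We use several other known ideas. The category just described belongs to almost ring theory \cite{GR03}. Passing from approximate splittings to generation through nilpotence of ghost maps follows Christensen \cite{Chr98} and Mathew \cite{Mat16}. Testing on valuation rings of rank at most one, and on their ultraproducts, is the technique of the arc-topology of Bhatt and Mathew \cite{BM21}. Cutting out subsets of a Berkovich space by idempotent algebras is familiar from the analytic geometry of Clausen and Scholze. Theorem 1.4 is parallel to Stevenson's dichotomy for absolutely flat rings \cite{Ste14}.

\textbf{Conventions}: Rings are commutative, and $\D(R)$ is the unbounded derived category. Tensor products are derived, and are taken over the ambient ring unless indicated. Colimits of complexes are homotopy colimits. We write $k(\p)$ for the residue field at a prime $\p$.

\section{\bf Preliminaries}

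We collect the facts about smashing subcategories and perfect rings that we need, and then describe the space $\X(R)$.

\subsection{Localizing and smashing subcategories}

\begin{rec}\label{rec:smash}
Since $R$ generates $\D(R)$, every localizing subcategory is a tensor ideal. We write $\Loc\langle\mathcal{C}\rangle$ for the localizing subcategory generated by a set $\mathcal{C}$. By Bousfield localization, it is the left orthogonal of its right orthogonal.

A localizing subcategory $\mathcal{S}$ is smashing if its inclusion has a right adjoint and $\mathcal{S}^{\perp}$ is closed under coproducts. By \cite[Theorem 3.5]{BF11}, smashing subcategories correspond to triangles $E\to R\to F$ with $E\otimes F=0$, and
\[
\mathcal{S}=\Loc\langle E\rangle=\ker(F\otimes-),\qquad \mathcal{S}^{\perp}=\ker(E\otimes-).
\]
The category $\mathcal{S}^{\perp}$ is closed under products. The intersection of two smashing subcategories is smashing and is generated by $E\otimes E'$. The localizing subcategory generated by a set of smashing subcategories is smashing. The telescope conjecture for $\D(R)$ asserts that each smashing subcategory is generated by perfect complexes.
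\end{rec}

\begin{df}
The Bousfield class of $X$ is $\ker(X\otimes-)$. A nonzero localizing subcategory is minimal if it has no nonzero proper localizing subcategory. A proper localizing subcategory $\mathcal{P}$ is prime if $X\otimes Y\in\mathcal{P}$ implies $X\in\mathcal{P}$ or $Y\in\mathcal{P}$.
\end{df}

\subsection{Perfect rings and valuation rings}

An $\mathbb{F}_p$-algebra is perfect if its Frobenius is bijective. The valuative dimension of $R$ is the supremum of the ranks of the valuation rings $V$ with $R/\p\subseteq V\subseteq k(\p)$, where $\p$ ranges over the primes. It equals the Krull dimension for noetherian rings, and is unchanged by perfection and by integral extensions.

\begin{rec}\label{rec:perf}
We use three published results. Schemes are quasi-compact and quasi-separated.
\begin{enumerate}
\item If $B\leftarrow A\to C$ are maps of perfect rings, then $B\otimes_A C$ is concentrated in degree $0$ \cite[Lemma 3.16]{BS17a}. It is a perfect ring, hence reduced.
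\item The functor $Y\mapsto \mathrm{R}\Gamma(Y_{\perf},\mathcal{O})$ on $\mathbb{F}_p$-schemes satisfies $v$-descent \cite[Section 4]{BS17a}. In particular it is a cdh sheaf: it vanishes on $\emptyset$, and sends Nisnevich squares and abstract blow-up squares to homotopy cartesian squares.
\item Let $R$ have finite valuative dimension. Let $\mathcal{F}$ be a cdh sheaf of complexes on $R$-schemes which turns cofiltered limits with affine transition maps into colimits. If $\mathcal{F}$ vanishes on all henselian valuation rings over $R$, then $\mathcal{F}(\mathrm{Spec}\,R)=0$ \cite[Section 2.4]{EHIK21}.
\end{enumerate}
\end{rec}

\begin{lem}\label{lem:milnor}
Let $V$ be a valuation domain with primes $0=\p_0\subsetneq\dots\subsetneq\p_n$. Then $V$ lies in the thick subcategory generated by the fields $k(\p_i)$ and the rank one valuation rings $V_i:=V_{\p_i}/\p_{i-1}$.
\end{lem}
\begin{proof}
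Use induction on $n$ and the exact sequences $0\to V\to V_{\q}\times V/\q\to k(\q)\to 0$, where $\q$ is prime.
\end{proof}

\subsection{The space of seminorms}

Let $R$ be perfect. Let $\mathcal{M}(R)$ be the set of multiplicative non-archimedean seminorms $R\to[0,1]$ with $|1|=1$, under pointwise convergence. This is the Berkovich spectrum of $R$ with its trivial norm \cite{Ber90}.

\begin{df}
We let $\X(R)$ be the quotient of $\mathcal{M}(R)$ by the rescalings $|\cdot|\mapsto|\cdot|^t$, $t>0$. A point is trivial if it takes only the values $0$ and $1$. For $f,g,a\in R$, set
\[
U(f,g):=\{|f|>|g|\},\qquad U_a:=\{0<|a|<1\}=U(a,0)\cap U(1,a).
\]
A point $v$ has a kernel $\p_v$ and defines a valuation ring $V_v\subseteq k(\p_v)$, which is a perfect $R$-algebra. If $v$ is trivial, then $V_v=k(\p_v)$. Otherwise $V_v$ has rank one and is not discrete.
\end{df}

\begin{lem}\label{lem:top}
\begin{enumerate}
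\item The sets $U(f,g)$ form a subbasis of the topology of $\X(R)$.
\item Each $U_a$ is Hausdorff, and the trivial points form a closed Hausdorff subspace. In particular, any two points are distinguished by some $U(f,g)$.
\item Every nonempty irreducible closed subset has an isolated point.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $U\subseteq\mathcal{M}(R)$ be open and stable under rescaling, and let $v\in U$. Choose a finite set $\Sigma\subseteq R$ and $0<\delta<1$ such that $U$ contains each seminorm within $\delta$ of $v$ on $\Sigma$.

Suppose $v\in U_a$. For $f\in\Sigma$ with $|f|_v>0$, impose a condition $|f|>|a|^{r}$. For $f\in\Sigma$ with $|f|_v<1$, impose a condition $|f|<|a|^{r'}$. We choose the positive exponents in $\mathbb{Z}[1/p]$ so that $v$ satisfies the conditions and so that $|a|_v^{r}$ and $|a|_v^{r'}$ are within $\delta$ of $|f|_v$. A point of $U_a$ satisfying these conditions can be rescaled to agree with $v$ on $a$, and then it lies in $U$.

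Suppose $v$ is trivial. Let $a$ be the product of the elements of $\Sigma\setminus\p_v$, and choose $N$ with $(1-\delta/2)^N<\delta$. Impose $|a|>0$, and $|f|<|a|^N$ for $f\in\Sigma\cap\p_v$. Given such a seminorm, rescale it so that $|a|=1-\delta/2$ if $|a|<1$, and raise it to a large power if $|a|=1$. In both cases the result lies in $U$.

(2) Two points of $U_a$, normalized at $a$, differ on some $f$. They are separated by $U(f,a^r)$ and $U(a^r,f)$ for a suitable $r$. The trivial points form the complement of $\bigcup_a U_a$, and two of them are separated by sets $U(f,0)$ and $U(1,f)$.

(3) Let $Z$ be irreducible and closed. If $Z$ meets some $U_a$, then $Z\cap U_a$ is irreducible and Hausdorff, so it is a point. Otherwise $Z$ itself is irreducible and Hausdorff.
\end{proof}

\section{\bf Valuation domains}

In this section we prove the minimality theorem on which the rest of the paper depends, and deduce Theorem 1.1. No assumption is made on the characteristic.

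\begin{nota}\label{nota:layer}
Until Theorem \ref{thm:min}, $V$ is a non-discrete valuation ring of rank one, with absolute value $|\cdot|$, maximal ideal $\m$, fraction field $K$ and residue field $l$. Set
\[
\chi:=K/\m,\qquad \D_{\circ}(V):=\{X\in\D(V)\mid X\otimes K=0=X\otimes l\}.
\]
The ideal $\m$ is flat and $\m\otimes\m=\m$, so $\chi\in\D_{\circ}(V)$. The triangles $\m\to V\to l$ and $\m\to K\to\chi$ show that $V$ lies in the thick subcategory generated by $K$, $l$ and $\chi$. They also show that
\[
X\cong X\otimes\m\cong\Sigma^{-1}X\otimes\chi\qquad\text{for }X\in\D_{\circ}(V).
\]
Thus $\D_{\circ}(V)=\Loc\langle\chi\rangle$, and each homology module $M$ of an object of $\D_{\circ}(V)$ is torsion and satisfies $\m M=M$.
\end{nota}

A morphism is a ghost if it is zero on homology. Every ideal of $V$ is flat and countably generated, so $V$ has global dimension at most $2$. Hence any composite of three ghosts in $\D(V)$ is zero \cite[Sections 3 and 8]{Chr98}.

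The next result takes the place of the split monomorphism of \cite[Lemma 6.5]{Xu26}.

\begin{prop}\label{prop:split}
Let $X\in\D_{\circ}(V)$ be nonzero. There is a nonzero $b\in\m$ with the following property, where $P:=V/b$. For each $a\in\m$ with $|a|>|b|$, there is a triangle
\[
G\xrightarrow{\ \varphi\ }P\xrightarrow{\ x\ }\Sigma^{i}X\otimes P
\]
such that $a\varphi\otimes Z$ is a ghost for every $Z\in\D(V)$.
\end{prop}
\begin{proof}
Some homology module $M$ of $X$ contains an element $z$ which is not killed by $\m$. Its annihilator $I$ is nonzero, so $\rho:=\sup_{c\in I}|c|$ satisfies $0<\rho<1$. Fix $b\in\m$ with $|b|>\rho$.

Given $a$, the density of the value group provides $c\in V$ with $|bc|<\rho<|bc/a|$. Then $cz$ is killed by $b$ but not by $b/a$. The homology of $X\otimes P$ surjects onto the $b$-torsion in the homology of $X$. So, after shifting $X$, there is a class $y\in H_0(X\otimes P)$ with $(b/a)y\neq0$. Since $by=0$, it extends to a map $x\colon P\to X\otimes P$. Let $\varphi$ be its fibre.

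Write $X$ as a filtered colimit of perfect complexes $X_\alpha$. As $P$ is compact, we may assume that $x$ lifts to compatible maps $x_\alpha\colon P\to X_\alpha\otimes P$. We claim that there are maps $r_\alpha$ with
\begin{equation}\label{eq:split}
r_\alpha x_\alpha=a\cdot\mathrm{id}_P .
\end{equation}
A perfect complex over $V$ is a finite sum of shifts of finitely presented cyclic modules. Hence $X_\alpha\otimes P$ is a finite sum of shifts of modules $V/d$ with $|d|\geq|b|$. The class $x_\alpha(1)$ is not killed by $b/a$. So it has a component $u\in V/d$, in some summand of degree $0$, with $|ub/a|>|d|$. Project onto this summand and apply $b/d\colon V/d\to V/b$. The composite with $x_\alpha$ is multiplication by $ub/d$, which divides $a$. This proves \eqref{eq:split}.

Now let $\eta\in H_*(P\otimes Z)$ be in the image of $\varphi\otimes Z$. It is killed by $x\otimes Z$, hence by some $x_\alpha\otimes Z$. By \eqref{eq:split}, $a\eta=0$.
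\end{proof}

\begin{thm}\label{thm:min}
Every nonzero $X\in\D_{\circ}(V)$ satisfies $\Loc\langle X\rangle=\D_{\circ}(V)$. In particular, the tensor product of two nonzero objects of $\D_{\circ}(V)$ is nonzero.
\end{thm}
\begin{proof}
Let $W\in\Loc\langle X\rangle^{\perp}$. It suffices to show that $\RHom(\chi,W)=0$.

Take $b$, $a$ and $\varphi$ as in Proposition \ref{prop:split}. We have
\[
a^3\varphi^{\otimes3}=(a\varphi\otimes P\otimes P)\circ(G\otimes a\varphi\otimes P)\circ(G\otimes G\otimes a\varphi),
\]
which is a composite of three ghosts and is therefore zero. The cone of $\varphi^{\otimes3}$ lies in $\Loc\langle X\rangle$, so $\varphi^{\otimes 3}$ induces an isomorphism on $\RHom(-,W)$. Hence $a^3$ kills the homology of $\RHom(P^{\otimes3},W)$. Since $P$ is a summand of $P^{\otimes3}$, it also kills the homology of $Y:=\RHom(P,W)$.

The element $b$ is fixed, while $|a|$ can be arbitrarily close to $1$. So $\m$ kills $H_*(Y)$. It follows that $\m\otimes Y=0$, and thus $Y\cong Y\otimes l$ is a complex of $l$-vector spaces. As $\chi\otimes l=0$, we obtain
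\[
\RHom(\chi\otimes P,W)=\RHom(\chi,Y)=0 .
\]
The module $\chi$ is divisible, so $\chi\otimes P$ is a shift of its $b$-torsion submodule $\chi[b]$. Moreover $\chi$ is the union of the modules $\chi[b^n]$, and these are iterated extensions of $\chi[b]$. Hence $\RHom(\chi,W)=0$.

Finally, if $X,X'\in\D_{\circ}(V)$ and $X\neq0$, then $\Loc\langle X\otimes X'\rangle$ contains $\chi\otimes X'\cong\Sigma X'$.
\end{proof}

Now let $V$ be a valuation domain with primes $0=\p_0\subsetneq\dots\subsetneq\p_n$, and let $V_i$ be as in Lemma \ref{lem:milnor}. For $i\geq1$, the prime $\p_i$ is idempotent exactly when $V_i$ is not discrete. In that case let $\chi_i$ be the module $\chi$ attached to $V_i$. Let $\mathcal{C}$ consist of the fields $k(\p_i)$ and these modules $\chi_i$.

\begin{thm}\label{thm:val}
The assignment $\mathcal{T}\mapsto\Loc\langle\mathcal{T}\rangle$ is a bijection from the subsets of $\mathcal{C}$ to the localizing subcategories of $\D(V)$.
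\end{thm}
\begin{proof}
If $V_i$ is discrete, then $k(\p_{i-1})/V_i$ is a union of modules of finite length. So $V_i\in\Loc\langle\mathcal{C}\rangle$ in every case, and $V\in\Loc\langle\mathcal{C}\rangle$ by Lemma \ref{lem:milnor}. Therefore
\[
\Loc\langle X\rangle=\Loc\langle X\otimes C\mid C\in\mathcal{C}\rangle\qquad\text{for all }X\in\D(V).
\]
If $X\otimes C\neq0$, then $\Loc\langle X\otimes C\rangle=\Loc\langle C\rangle$. This is clear when $C$ is a field. For $C=\chi_i$ it follows from Theorem \ref{thm:min} by restriction of scalars, because $X\otimes\chi_i\in\D_{\circ}(V_i)$. This proves surjectivity.

For injectivity, we show that $C\otimes C'=0$ for distinct $C,C'\in\mathcal{C}$. The displayed formula then forces $C\otimes C\neq 0$, so $\mathcal{T}$ is the set of those $C$ which do not annihilate $\Loc\langle\mathcal{T}\rangle$.

An element of $\p_i\setminus\p_{i-1}$ acts invertibly on the members of $\mathcal{C}$ of index less than $i$, and locally nilpotently on those of index $i$. So only $k(\p_i)\otimes\chi_i$ remains, and we may assume that $\p_i$ is maximal. Since $\p_i$ is flat and $\p_i\p_{i-1}=\p_{i-1}$, we have $k(\p_i)\otimes V_i=k(\p_i)$. Hence $k(\p_i)\otimes\chi_i=k(\p_i)\otimes_{V_i}\chi_i=0$.
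\end{proof}

\begin{ex}
Keller's ring is a non-discrete valuation ring of rank one. Its derived category has exactly eight localizing subcategories, generated by the subsets of $\{K,l,K/\m\}$. Five of them are smashing \cite{BS17b}.
\end{ex}

\section{\bf Support for perfect rings}

From now on, $R$ is a perfect $\mathbb{F}_p$-algebra of finite valuative dimension. We define a support in $\X(R)$, show that it detects vanishing and respects tensor products, and determine the objects supported at one point.

\begin{df}
The characteristic object of $v\in\X(R)$ is the $R$-module $\chi_v$ defined as follows. If $v$ is trivial, then $\chi_v:=k(\p_v)$. Otherwise $\chi_v$ is the module $\chi$ attached to $V_v$. The support of $X\in\D(R)$ is
\[
\Supp(X):=\{v\in\X(R)\mid X\otimes\chi_v\neq0\}.
\]
The support of a subcategory is the union of the supports of its objects.
\end{df}

\begin{prop}\label{prop:supp}
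Let $X,Y\in\D(R)$.
\begin{enumerate}
\item If $v\in\Supp(X)$, then $\chi_v\in\Loc\langle X\rangle$.
\item $\Supp(X\otimes Y)=\Supp(X)\cap\Supp(Y)$.
\item If $\Supp(X)=\emptyset$, then $X=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (1) and (2) are clear at a trivial point. At a nontrivial point $v$, the objects $X\otimes\chi_v$ and $Y\otimes\chi_v$ lie in $\D_{\circ}(V_v)$, and their tensor product over $V_v$ is $\Sigma X\otimes Y\otimes\chi_v$. So (1) and (2) follow from Theorem \ref{thm:min}.

Suppose that $\Supp(X)=\emptyset$. The trivial points give $X\otimes L=0$ for every field $L$ over $R$. By Notation \ref{nota:layer}, $X\otimes V_v=0$ for every $v$. A valuation ring of rank at most one over $R$ is an algebra over some $V_v$, so it too annihilates $X$. By Lemma \ref{lem:milnor}, the same holds for valuation rings of finite rank. An arbitrary valuation ring $V$ over $R$ contains $V\cap k(\p)$, where $\p$ is the kernel of $R\to V$, and this subring has finite rank. Hence $X\otimes V=0$ for all valuation rings $V$ over $R$.

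Now set $\mathcal{F}(T):=X\otimes\mathrm{R}\Gamma(T_{\perf},\mathcal{O})$ for an $R$-scheme $T$. Tensoring with $X$ preserves homotopy cartesian squares and filtered colimits, so $\mathcal{F}$ is as in Recollection \ref{rec:perf}(3). Its value on a valuation ring $V$ is $X\otimes V_{\perf}=0$. Therefore $X=\mathcal{F}(\mathrm{Spec}\,R)=0$.
\end{proof}

We next construct idempotent algebras which cut out the inequalities $|f|\leq|g|$.

\begin{cons}\label{cons:A}
Let $\Lambda:=\mathbb{F}_p[x^{1/p^\infty},y^{1/p^\infty}]$. Let $A\subseteq\Lambda[1/y]$ be the perfect $\Lambda$-algebra spanned by $1$ and the monomials $x^iy^j$ with $i\geq0$ and $i+j>0$. For $f,g\in R$, map $\Lambda$ to $R$ by $x\mapsto f$ and $y\mapsto g$. Set $A(f,g):=A\otimes_\Lambda R$, and let $E(f,g)$ be the fibre of $R\to A(f,g)$.
\end{cons}

\begin{lem}\label{lem:idem}
The triangle $E(f,g)\to R\to A(f,g)$ is idempotent. The support of $E(f,g)$ is $U(f,g)$, and the support of $A(f,g)$ is its complement.
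\end{lem}
\begin{proof}
Two maps from $A$ to a field which agree on $\Lambda$ are equal. If $y$ has nonzero image, this holds because $A[1/y]=\Lambda[1/y]$. Otherwise both maps kill every nonconstant monomial, since some power of it is divisible by $y$ in $A$. So the elements $u\otimes1-1\otimes u$ of $A\otimes_\Lambda A$ are nilpotent. By Recollection \ref{rec:perf}(1) they vanish, and $A\otimes_\Lambda A\cong A$. This gives idempotence.

Let $v\in\X(R)$, and write $V:=V_v$. If $|f|\leq|g|$, then $\Lambda\to V$ extends to $A$. Indeed, if $g\neq0$ in $V$ we send $x/y$ to $f/g$, and otherwise we kill all nonconstant monomials. By idempotence, $E(f,g)\otimes V=0$.

It remains to show that $A(f,g)\otimes\chi_v=0$ when $|f|>|g|$. Choose $N$ with $|g|^N<|f|^{N+1}$, and write $g^N=cf^{N+1}$ with $c$ in the maximal ideal of $V$. Let $z$ be the image of $x^{N+1}y^{-N}$ in the perfect ring $B:=A(f,g)\otimes V$. Then $f^{N+1}(1-cz)=0$. Since $B$ is reduced,
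\[
f^{1/p^n}(1-cz)=0\qquad\text{for all }n .
\]
If $v$ is trivial, then $c=0$ and $f$ is a unit, so $B=0$. Otherwise, let $M$ be a homology module of $B\otimes_V\chi_v\in\D_{\circ}(V)$. It is a $B$-module on which $c$ is locally nilpotent, so $1-cz$ acts invertibly on it. Hence all $p$-power roots of $f$ kill $M$. They generate an ideal containing $\m$, so $M=\m M=0$.
\end{proof}

\begin{prop}\label{prop:point}
For each $v\in\X(R)$ we have $\Supp(\chi_v)=\{v\}$, and
\[
\{X\in\D(R)\mid\Supp(X)\subseteq\{v\}\}=\Loc\langle\chi_v\rangle .
\]
\end{prop}
\begin{proof}
If $w\neq v$, then some $U(f,g)$ contains exactly one of them. By Lemma \ref{lem:idem}, tensoring with $E(f,g)$ fixes one of $\chi_v,\chi_w$ and kills the other. So $\chi_v\otimes\chi_w=0$, and $\Supp(\chi_v)=\{v\}$ by Proposition \ref{prop:supp}(3).

Write $V:=V_v$. We claim that $\chi_v\to V\otimes\chi_v$ is an isomorphism. The kernel $J$ of the multiplication $V\otimes V\to V$ is generated by the elements $u\otimes1-1\otimes u$. If $u=f/g$ with $f\in R$ and $g\in R\setminus\p_v$, then $g$ kills this element. As $V\otimes V$ is a perfect ring, so does every $p$-power root of $g$. Thus $J=0$ if $v$ is trivial, and $\m J=0$ otherwise. In both cases $J\otimes_V\chi_v=0$, which proves the claim.

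Suppose $\Supp(X)\subseteq\{v\}$. By the claim, the cone of $X\to X\otimes V$ has empty support, so $X\cong X\otimes V$. If $v$ is trivial we are done. Otherwise $X$ is annihilated by every field over $R$, so $X\otimes V$ lies in $\D_{\circ}(V)$, which is generated by $\chi_v$.
\end{proof}

\begin{thm}\label{thm:bous}
Support induces a bijection from the Bousfield classes of $\D(R)$ to the subsets of $\X(R)$. The minimal localizing subcategories are exactly the $\Loc\langle\chi_v\rangle$, and these are pairwise distinct.
\end{thm}
\begin{proof}
By Proposition \ref{prop:supp}, $X\otimes Y=0$ if and only if $\Supp(X)$ and $\Supp(Y)$ are disjoint. So $\Supp(X)$ and the Bousfield class of $X$ determine each other. A subset $T$ is the support of $\bigoplus_{v\in T}\chi_v$.

By Proposition \ref{prop:supp} again, a nonzero localizing subcategory contains $\chi_v$ for each $v$ in its support, which is nonempty. The second statement now follows from Proposition \ref{prop:point}.
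\end{proof}

\section{\bf Smashing subcategories}

In this section we prove Theorem 1.2 and compute the prime localizing subcategories. The main point is that the support of a smashing subcategory is open.

Let $\mathcal{S}$ be smashing, with triangle $E\to R\to F$. By Proposition \ref{prop:supp}, the supports of $E$ and $F$ are complementary, and
\begin{equation}\label{eq:S}
\mathcal{S}=\{X\in\D(R)\mid\Supp(X)\subseteq\Supp(E)\}.
\end{equation}

\begin{lem}\label{lem:local}
We have $v\notin\Supp(E)$ if and only if $E\otimes V_v=0$.
\end{lem}
\begin{proof}
Only the forward implication at a nontrivial point needs proof. Use Notation \ref{nota:layer} for $V:=V_v$, and suppose $E\otimes\chi_v=0$. Then every object of $\D_{\circ}(V)$, viewed over $R$, lies in $\mathcal{S}^{\perp}$. Fix a nonzero $t\in\m$. The modules $\m/t^n\m$ lie in $\D_{\circ}(V)$, so
\[
N:=\prod_{n\geq1}\m/t^n\m\in\mathcal{S}^{\perp},\qquad\text{that is,}\qquad E\otimes N=0 .
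\]
Choose $c_n\in\m$ with $|c_n|\to1$. The element $(c_n)$ of $N$ is not torsion, and is not divisible by any element of $\m$. So $N\otimes_VL\neq0$ for both $L=K$ and $L=l$. Since $(E\otimes L)\otimes_L(N\otimes_VL)=0$, we get $E\otimes K=0=E\otimes l$. Together with $E\otimes\chi_v=0$, this gives $E\otimes V=0$.
\end{proof}

\begin{prop}\label{prop:open}
The set $\Supp(E)$ is open in $\X(R)$.
\end{prop}
\begin{proof}
Let $I\subseteq\mathcal{M}(R)$ be the preimage of the complement of $\Supp(E)$. Let $v$ lie in the closure of $I$, and choose an ultrafilter $\mathcal{U}$ on $I$ converging to $v$. By Lemma \ref{lem:local}, the ring $B:=\prod_{w\in I}V_w$ lies in $\mathcal{S}^{\perp}$, so $E\otimes B=0$.

The formula $|(b_w)|:=\lim_{\mathcal{U}}|b_w|_w$ defines a multiplicative non-archimedean seminorm $B\to[0,1]$ which restricts to $v$ on $R$. Let $V'$ be its valuation ring. As $V'$ is a $B$-algebra, $E\otimes V'=0$. The map $V_v\to V'$ is a local injection of valuation rings, hence faithfully flat. So $E\otimes V_v=0$ and $v\in I$. Thus $I$ is closed.
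\end{proof}

\begin{thm}\label{thm:smash}
The assignment $U\mapsto\{X\mid\Supp(X)\subseteq U\}$ is an isomorphism from the lattice of open subsets of $\X(R)$ to the lattice of smashing subcategories of $\D(R)$.
\end{thm}
\begin{proof}
By \eqref{eq:S} and Proposition \ref{prop:open}, a smashing subcategory is determined by its support, which is open. Conversely, Lemma \ref{lem:top}(1) shows that an open set $U$ is a union of sets $U(f_1,g_1)\cap\dots\cap U(f_n,g_n)$. The corresponding objects $E(f_1,g_1)\otimes\dots\otimes E(f_n,g_n)$ generate a smashing subcategory, by Lemma \ref{lem:idem} and Recollection \ref{rec:smash}. Its support is $U$.
\end{proof}

We write $E_U\to R\to F_U$ for the triangle attached to an open set $U$. The space $\X(R)$ is sober by Lemma \ref{lem:top}, so it is the smashing spectrum of $\D(R)$ in the sense of \cite{BS21}.

\begin{cor}
The telescope conjecture holds for $\D(R)$ if and only if $R$ has Krull dimension zero.
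\end{cor}
\begin{proof}
Suppose $\p\subsetneq\q$ are primes, and choose $a\in\q\setminus\p$. Take a valuation ring of $k(\p)$ centred at $\q$. One of its rank one subquotients gives a point of $U_a$. The nonempty open set $U_a$ contains no trivial point, whereas the support of a nonzero perfect complex does. So the corresponding smashing subcategory is not compactly generated.

If $R$ has dimension zero, then it is absolutely flat. Each $U(f,g)$ is then the support of a direct summand of $R$, so all smashing subcategories are compactly generated.
\end{proof}

\begin{ex}
Let $R$ be the perfection of $k[[x,y]]$. The nontrivial points with $|x|,|y|<1$ form the valuative tree; compare \cite{FJ04}. The monomial valuations with $|y|=|x|^s$, for $0<s<\infty$, form a real interval inside the Hausdorff open set $U_x$. In particular, the smashing spectrum of $\D(R)$ is not a spectral space.
\end{ex}

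\begin{thm}\label{thm:prime}
The prime localizing subcategories of $\D(R)$ are exactly the subcategories $\ker(\chi_v\otimes-)$ for $v\in\X(R)$, and these are pairwise distinct.
\end{thm}
\begin{proof}
These subcategories are prime and distinct by Propositions \ref{prop:supp} and \ref{prop:point}.

Let $\mathcal{P}$ be prime. For each open $U$, exactly one of $E_U$ and $F_U$ lies in $\mathcal{P}$. Let $U_0$ be the union of the open sets $U$ with $E_U\in\mathcal{P}$. Then $E_{U_0}\in\mathcal{P}$. Since $E_{U\cap U'}=E_U\otimes E_{U'}$, the complement $Z$ of $U_0$ is nonempty and irreducible. By Lemma \ref{lem:top}(3), there is an open set $U$ such that $U\cap Z$ is a single point $v$.

Set $Q:=E_U\otimes F_{U_0}$. Neither factor lies in $\mathcal{P}$, so $Q\notin\mathcal{P}$, and $X\in\mathcal{P}$ if and only if $X\otimes Q\in\mathcal{P}$. The support of $Q$ is $\{v\}$. If $v\notin\Supp(X)$, then $X\otimes Q=0$. If $v\in\Supp(X)$, then $X\otimes Q$ generates $\Loc\langle\chi_v\rangle$, which contains $Q$ by Proposition \ref{prop:point}. Hence $X\in\mathcal{P}$ if and only if $v\notin\Supp(X)$.
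\end{proof}

\section{\bf Perfections of noetherian rings}

We now determine when support classifies all localizing subcategories of a perfection. Recall that a space is scattered if each nonempty closed subset has an isolated point.

\begin{prop}\label{prop:scat}
If $\X(R)$ is scattered, then support induces a bijection from the localizing subcategories of $\D(R)$ to the subsets of $\X(R)$.
\end{prop}
\begin{proof}
Let $\mathcal{L}$ be generated by all the $\chi_v$, and let $U_0$ be the largest open set with $E_{U_0}\in\mathcal{L}$. Suppose that $U_0\neq\X(R)$. Then there is an open set $U$ such that $U\setminus U_0$ is a single point. By Proposition \ref{prop:point}, $E_U\otimes F_{U_0}\in\mathcal{L}$. Since also $E_U\otimes E_{U_0}\in\mathcal{L}$, we get $E_U\in\mathcal{L}$, a contradiction. Hence $R\in\mathcal{L}$.

It follows that $X\in\Loc\langle X\otimes\chi_v\mid v\in\X(R)\rangle$ for every $X$. By Proposition \ref{prop:supp}(1), $\Loc\langle X\rangle=\Loc\langle\chi_v\mid v\in\Supp(X)\rangle$. As $\Supp(\chi_v)=\{v\}$, this proves the claim.
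\end{proof}

\begin{thm}\label{thm:dich}
Let $R$ be the perfection of a noetherian $\mathbb{F}_p$-algebra $R_0$ of finite Krull dimension $d$.
\begin{enumerate}
\item If $d\leq1$, then support induces a bijection from the localizing subcategories of $\D(R)$ to the subsets of $\X(R)$.
\item If $d\geq2$, then $\Loc\langle\chi_v\mid v\in\X(R)\rangle$ is a proper subcategory with full support.
\end{enumerate}
\end{thm}
\begin{proof}
(1) A nontrivial point has a minimal prime $\p$ of $R_0$ as its kernel. It comes from a maximal ideal of the normalization of $R_0/\p$, which is a Dedekind domain by the Krull--Akizuki theorem. So each $U_a$ is finite, hence discrete, and the nontrivial points are isolated in $\X(R)$.

Let $Z$ be a nonempty closed set of trivial points. Choose $v\in Z$ with maximal kernel, and write $\p_v$ as the radical of $(g_1,\dots,g_n)$. Then $\bigcap_iU(1,g_i)$ meets $Z$ only in $v$. So $\X(R)$ is scattered, and Proposition \ref{prop:scat} applies.

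(2) Choose a two-dimensional local domain which is a quotient of a localization of $R_0$, and choose $x,y\in R_0$ giving a system of parameters for it. By Cohen's structure theorem, a quotient domain of its completion is a finite extension of some $k[[x,y]]$. Extending monomial valuations, we obtain for each real $s>0$ a point $v_s\in U_x\cap U_y$ with $|y|=|x|^s$.

Let $E:=E(x,0)\otimes E(1,x)\otimes E(y,0)\otimes E(1,y)$, which is the idempotent attached to $U_x\cap U_y$. With $r$ ranging over the positive elements of $\mathbb{Z}[1/p]$, set
\[
H_s:=E\otimes\bigotimes_{r<s}A(y,x^r)\otimes\bigotimes_{r>s}A(x^r,y),
\]
where the infinite tensor products are colimits along the unit maps. By Lemma \ref{lem:idem}, $H_s\otimes\chi_w\cong\chi_w$ if $w\in U_x\cap U_y$ and $|y|_w=|x|_w^s$, and $H_s\otimes\chi_w=0$ otherwise. The rings $\Lambda$ and $A$ are countable, so $E$ and $H_s$ are countable colimits of perfect complexes. Hence $\RHom(E,-)$ and $\RHom(H_s,-)$ commute with $\aleph_1$-filtered colimits.

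Consider the module
\[
W:=\operatorname*{colim}_{N}\ \prod_{s\notin N}\chi_{v_s},
\]
where $N$ runs over the countable subsets of $(0,\infty)$ and the transition maps are the projections.

Let $s\neq s'$, and choose $r$ strictly between them. One of $U(y,x^r)$ and $U(x^r,y)$ contains $\Supp(H_s)$ and omits $v_{s'}$. So $H_s$ lies in the corresponding smashing subcategory, and $\chi_{v_{s'}}$ lies in its right orthogonal. Thus $\RHom(H_s,\chi_{v_{s'}})=0$, and therefore $\RHom(H_s,W)=0$ for every $s$. Each $w\in U_x\cap U_y$ satisfies $\chi_w\cong\chi_w\otimes H_s$ for some $s$, so
\[
\RHom(\chi_w,W)=0\qquad\text{for all }w\in U_x\cap U_y .
\]

On the other hand, $\RHom(E,\chi_{v_s})\neq0$ for each $s$, because $\chi_{v_s}$ is a nonzero object of $\Loc\langle E\rangle$. In some fixed degree, its homology is nonzero for uncountably many $s$. Hence $\RHom(E,W)\neq0$.

If the objects $\chi_w$ generated $\D(R)$, then $E$ would lie in
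\[
\Loc\langle E\otimes\chi_w\mid w\in\X(R)\rangle=\Loc\langle\chi_w\mid w\in U_x\cap U_y\rangle ,
\]
which is left orthogonal to $W$. This contradiction completes the proof.
\end{proof}

The subcategory in Theorem \ref{thm:dich}(2) is not a Bousfield class, by Theorem \ref{thm:bous}. It is, however, generated by objects of the form $E_U\otimes F_{U'}$. This suggests a question that our results leave open.

\begin{quest}\label{quest}
Let $R$ be the perfection of $k[[x,y]]$. Is every localizing subcategory of $\D(R)$ generated by objects $E_U\otimes F_{U'}$, with $U$ and $U'$ open in $\X(R)$?
\end{quest}

\end{document}
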